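# Closed orbits of quasigeodesic flows on arbitrary closed 3-manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Frankel proved that every quasigeodesic flow on a closed hyperbolic 3-manifold has a closed orbit. We remove the hyperbolicity hypothesis: every continuous, uniformly quasigeodesic flow on a closed 3-manifold has a closed orbit, unless the manifold is flat or a Nil manifold. Both exceptions occur. If the manifold has a hyperbolic piece, there are exponentially many closed orbits.

## 1. Introduction

Let $M$ be a closed connected Riemannian 3-manifold, with universal cover $\widetilde M$ and deck group $G$. A flow is a continuous $\mathbb R$-action, and $\varphi_t$ denotes its lift to $\widetilde M$. We call the flow *quasigeodesic* if there is $\kappa$ such that
$$|t|/\kappa-\kappa\le d(x,\varphi_tx)\le \kappa|t|+\kappa\qquad(x\in\widetilde M,\ t\in\mathbb R).\tag{1.1}$$
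This is the uniformly quasigeodesic condition of [Fr]. (By compactness, orbits leave balls in uniformly bounded time, so they may be parametrized by time.) On hyperbolic manifolds uniformity is automatic [C, Lemma 3.10]. On other manifolds it is part of our hypothesis.

**Previous results.** Frankel [Fr] proved Calegari's conjecture that quasigeodesic flows on closed hyperbolic 3-manifolds have closed orbits. Frankel and Landry [FL] went further: such a flow has a closed invariant subset that is orbit semiconjugate to a pseudo-Anosov flow. Both theorems require $M$ to be hyperbolic. For a different class, the real analytic geodesible flows, Rechtman [R] obtained closed orbits on all closed 3-manifolds except certain torus bundles. I know of no earlier result for arbitrary quasigeodesic flows on Sol manifolds, on non-geometric manifolds, or on all Seifert manifolds with hyperbolic base.

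**Theorem A.** *Every quasigeodesic flow on a closed 3-manifold $M$ has a closed orbit, unless $M$ is finitely covered by a torus bundle with unipotent monodromy, that is, unless $M$ is flat or Nil. Every such torus bundle carries a quasigeodesic flow without closed orbits.*

**Theorem B.** *Let $M$ be orientable and irreducible, with at least one hyperbolic piece in its geometric decomposition. For every quasigeodesic flow on $M$ there is $c>0$ such that, for all large $T$, there are at least $e^{cT}$ pairwise non-freely-homotopic closed orbits of period at most $T$.*

For hyperbolic $M$, Theorem B can also be deduced from [FL]. Our proof uses neither universal circles nor pseudo-Anosov flows.

Frankel conjectured in the last section of [Fr] that his theorem extends to *product-covered* flows, those whose lift is conjugate to the vertical flow on $\mathbb R^3$. It does not.

**Proposition C.** *Some closed hyperbolic 3-manifold carries a product-covered flow without closed orbits. Its fundamental group therefore acts freely and cocompactly on the plane.*

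Sections 3, 4 and 5 treat hyperbolic pieces, Seifert pieces and Sol geometry by three independent arguments. Notation introduced in each of them is local to that section.

## 2. The flow space

Closed orbits in finite covers project to closed orbits, so we assume that $M$ is orientable. By (1.1) the lifted action is free and proper. Hence the quotient $\nu:\widetilde M\to P$ is a trivial principal $\mathbb R$-bundle, and $P$ is a simply connected surface [Wh]. The infinite group $G$ acts on $P$ preserving orientation. A fixed point of a nontrivial element gives a closed orbit.

If $P=S^2$, such a fixed point exists. So assume $P\cong\mathbb R^2$. Then $M$ is aspherical and $G$ is torsion-free. Write $r_x=\varphi_{[0,\infty)}x$. The complement $\widetilde M\setminus r_x$ is contractible.

We use Brouwer's free disc lemma (see [LR, §1]). Let $h$ be an orientation-preserving homeomorphism of the plane without fixed points. If a connected open set $U$ is *free*, meaning $hU\cap U=\emptyset$, then the sets $h^nU$ are pairwise disjoint. In particular, all $h$-orbits tend to infinity.

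**Lemma 2.1.** *Suppose $h\in G$ has no fixed point in $P$, and $K\subset\widetilde M$ is compact. There is $N$ such that, for every orbit, the times spent in $\langle h\rangle K$ are covered by $N$ intervals of length $N$.*

*Proof.* Cover $\nu(K)$ by finitely many free discs. Their number bounds the number of translates $h^nK$ that an orbit meets. Now apply (1.1). ∎

The next lemma is a parametrized form of Handel's uniqueness theorem for translation arcs [Ha, Corollary 6.3]. We follow Le Roux's argument with critical discs [LR, §1]. Let $\mathcal U\subset P\times P$ be the interior of
$$\{(p,q):q\ne h^np\text{ for all }n\notin\{0,1\}\},$$
and let $\mathcal U_p$ be its slice at $p$.

**Lemma 2.2.** *Suppose $h\in G$ has no fixed point in $P$, and the subgroup $H$ centralizes $h$.*

1. *There is a continuous $H$-equivariant family of paths $\alpha_x$ from $x$ to $hx$, for $x\in\widetilde M$, with $\nu\alpha_x\subset\mathcal U_{\nu x}$. In particular, $\alpha_x$ misses the orbit of $h^nx$ for $n\notin\{0,1\}$.*
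2. *There is a continuous $H$-equivariant family of paths from $h^{-1}x$ to $hx$ that miss $r_x$.*

*Proof.* If $U$ is connected, open and free, then $U\times U$ and $U\times hU$ lie in $\mathcal U$.

A *chart at $p$* is an orientation-preserving homeomorphism $(\mathbb R^2,0)\to(P,p)$. In such a chart, let $\Delta$ be the smallest closed round disc about $p$ that is not free. Its interior $O$ is free. For $z\in\Delta\cap h\Delta$, the *standard path* from $p$ to $hp$ consists of the radius from $p$ to $z$, followed by the $h$-image of the radius from $h^{-1}z$ to $p$. Each radius is free, so it has a free connected neighbourhood. Thus standard paths lie in $\mathcal U_p$.

Two standard paths in the same chart form a Jordan curve $\Sigma\subset O\cup hO\cup\{z,z'\}$. The sets
$$\bigcup_{j\ge2}h^j(O\cup\{z\}),\qquad \bigcup_{j\le-1}h^j(O\cup\{h^{-1}z\})$$
are connected and unbounded. Each misses $\Sigma$ unless it contains $z'$. In that case the corresponding set formed with $z'$ misses $\Sigma$, because $h$ has no periodic point. So the inside of $\Sigma$ misses $h^nO$ for $n\notin\{0,1\}$, and lies in $\mathcal U_p$. The two paths are therefore homotopic in $\mathcal U_p$.

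If charts converge, then the radii of their discs $\Delta$ converge, and their standard paths subconverge to a standard path. Since $\mathcal U$ is open and the space of charts at $p$ is connected, the homotopy class of standard paths depends only on $p$. For the same reason, the set of pairs $(x,\alpha)$ with $\nu\alpha$ in this class is open among all pairs with $\alpha$ a path from $x$ to $hx$. This set is $H$-invariant.

Its quotient by $H$ is an open subset of a fibration over $\widetilde M/H$, hence a Serre microfibration. The fibres are weakly contractible, since planar domains are aspherical. Such a microfibration is a Serre fibration [We, Lemma 2.2], and so has a section. This proves (1). The same argument proves (2), using the contractible sets $\widetilde M\setminus r_x$. ∎

## 3. Hyperbolic pieces: proof of Theorem B

The group $G$ is non-elementary hyperbolic relative to its maximal graph-manifold subgroups and the remaining JSJ torus groups [D; AFW, §7.2]. Its Bowditch boundary $Z$ compactifies $\widetilde M$. Fix a metric $\varrho$ on $\widetilde M\cup Z$. We use three known facts (see [Ge]).

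* **(R1)** $Z$ is infinite and $G$ acts minimally on it.
* **(R2)** The action on distinct pairs is cocompact. So there is $\varepsilon>0$ such that any two distinct points of $Z$ can be moved to distance at least $8\varepsilon$.
* **(R3)** Uniform quasigeodesics, and sets of uniformly bounded $d$-diameter, have arbitrarily small $\varrho$-diameter once they miss a sufficiently large compact set.

For (R3), such sets are small in any exponential Floyd metric (Karlsson's lemma [Ka]), and one such Floyd completion maps continuously onto the Bowditch completion [Ge].

By (R3), the limits $e^\pm(\nu x)=\lim_{t\to\pm\infty}\varphi_tx$ exist locally uniformly. They define continuous equivariant maps $e^\pm:P\to Z$, which are nonconstant by (R1). Write $e=e^+$, and fix a section $\iota:P\to\widetilde M$. The next lemma extends [C, Lemma 4.8].

**Lemma 3.1.** *If $D\subset P$ is compact with frontier $\partial D$, then $e(D)=e(\partial D)$.*

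*Proof.* Suppose $p\in D$ and $e(p)\notin e(\partial D)$. Put $x=\iota(p)$. The frontier of the tube $\varphi_{[0,\infty)}\iota(D)$ accumulates in $Z$ only on $e(\partial D)$. By (R3), a ball of any fixed radius about $\varphi_nx$ therefore lies in the tube for large $n$.

Choose $g_n\in G$ with $g_n\varphi_nx$ bounded. Along a subsequence, $g_n\iota(D)$ converges to a point $\zeta\in Z$. For any $y\in\widetilde M$, the point $g_n^{-1}y$ eventually lies in the tube, so the backward ray of $y$ meets $g_n\iota(D)$. Hence $e^-\equiv\zeta$, a contradiction. ∎

Choose a compact $K\subset\widetilde M$ such that any piece of orbit missing $K$ has $\varrho$-diameter less than $\varepsilon$. Fix a closed disc $D\supset\nu(K)$ on which $e$ is nonconstant. Factor $e|_D=l\circ q$, where $q:D\to Y$ collapses the components of the fibres. Then $Y$ is a locally connected continuum, and $l$ is nonconstant on every nondegenerate subcontinuum.

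Every fibre of $q$ meets $\partial D$. Otherwise it would have a compact neighbourhood whose frontier misses the corresponding fibre of $e$, contradicting Lemma 3.1.

**Lemma 3.2.** *$Y$ is a dendrite. There are finitely many arcs $\beta_i\subset Y$ such that every subcontinuum whose $l$-image has diameter at least $\varepsilon$ contains some $\beta_i$.*

*Proof.* It suffices for the first assertion to separate any two points $y_0,y_1$ by a third [N, Theorem 10.2]. We use the argument of [Fr, §6]. Take a closed connected neighbourhood of $y_1$ missing $y_0$, and let $U$ be the component of its complement containing $y_0$. Both $U'=q^{-1}U$ and $D\setminus U'$ are connected. Hence $U'\cap\partial D$ is a single arc, with endpoints $a,b$, and the frontier $F$ of $U'$ in $D$ is connected by unicoherence.

Let $x_n\in U'$ tend to $x\in F$. The fibre through $x_n$ meets the arc $(a,b)$. So the fibre through $x$ meets its closure, and therefore contains $a$ or $b$. Since $F$ is connected, $q(F)$ is a single point. It separates $y_0$ from $y_1$.

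Now cover $Y$ by finitely many continua whose $l$-images have diameter less than $\varepsilon/3$. Any two disjoint members are joined by a unique minimal arc, which lies in every continuum meeting both. These arcs are the $\beta_i$. ∎

**Lemma 3.3.** *Every arc $\beta\subset Y$ has a subarc $J$ for which there is $g\in G$ such that, with $Q=q^{-1}J$:*

1. *$gQ\subset D$ and $\operatorname{diam}e(gQ)\ge\varepsilon$;*
2. *$\varrho(e^+(gp),e^-(gp))\ge\varepsilon$ for all $p\in Q$;*
3. *for each $p\in Q$, $\iota(gp)=\varphi_t(g\iota(p))$ with $t\ge1$.*

*Proof.* Take subarcs $I_n\subset\beta$ shrinking to a point, and $g_n$ with $\operatorname{diam}g_nl(I_n)\ge8\varepsilon$. Then $g_n\to\infty$, so we may assume $g_n\iota(D)\to\zeta\in Z$. Some point of $g_nl(I_n)$ is at distance at least $4\varepsilon$ from $\zeta$. Following the arc until it leaves the $\varepsilon$-ball about that point gives $J_n\subset I_n$ such that $g_nl(J_n)$ has diameter at least $\varepsilon$ and distance at least $3\varepsilon$ from $\zeta$.

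For large $n$ and $p\in q^{-1}J_n$, the forward ray of $g_n\iota(p)$ therefore meets $K$. The time at which it does so tends to infinity with $n$, uniformly in $p$. This gives (1) and (3). By (1.1), the backward ray of $g_n\iota(p)$ misses $K$. So $e^-(g_np)$ is within $2\varepsilon$ of $\zeta$, which gives (2). ∎

*Proof of Theorem B.* A pair $(J,g)$ from Lemma 3.3 induces a continuous map $J\to Y$, $q(p)\mapsto q(gp)$. Its image contains some $\beta_j$. In each $\beta_i$ choose two subarcs with disjoint $l$-images, and apply the lemma to both. This gives a finite directed graph on the $\beta_i$, with two edges labelled $(J,g)$ leaving each vertex.

Consider a closed path $(J_1,g_1),\dots,(J_n,g_n)$, and put $w=g_n\cdots g_1$. The image of each $J_k$ covers the next, cyclically. By compactness, some point of $J_1$ follows this periodic itinerary forever. Any $p$ in its fibre satisfies $w^jp\in D$ for all $j\ge0$. By (3), $w\ne1$. By Brouwer's lemma, $w$ has a fixed point in $P$.

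Fix a base point $o\in\widetilde M$. By (3) and (R3), $w^{-j}o\to e(p)$. Different closed paths of the same length at the same vertex give different points $e(p)$, because their first differing edges have disjoint $l$-images. So they give different elements $w$. Using a terminal strongly connected component of the graph, we obtain at least $c\,2^n$ such elements of word length $O(n)$.

Let $p_\infty$ be a limit point of $(w^jp)$. Then $w^{\mp j}o\to e^\pm(p_\infty)$, and these two points are at least $\varepsilon$ apart by (2). Every $w$-invariant orbit has the same two endpoints, so it meets $K$. In particular it projects to a closed orbit of period at most $Cn$, for a constant $C$.

Let $\mathcal O$ be a maximal family of pairwise non-freely-homotopic closed orbits of period at most $Cn$. Each $w$ preserves a lift of a member of $\mathcal O$, and that lift meets $K$. Each member has $O(n)$ lifts meeting $K$, and the stabilizer of each such lift has $O(n)$ elements of word length $O(n)$. Hence $|\mathcal O|\ge c'2^n/n^2$. ∎

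## 4. Seifert manifolds and graph manifolds

**Theorem 4.1.** *A quasigeodesic flow has a closed orbit if $M$ is a Seifert manifold with hyperbolic base or a non-geometric graph manifold.*

Assume there is no closed orbit. After passing to a finite cover, there are two cases.

* $M$ is a principal circle bundle over a closed orientable hyperbolic surface $S$. We regard $M$ as its only piece.
* Every piece is $S\times S^1$, with $S$ orientable of genus at least $2$ [KL, §2], and the fibres of adjacent pieces are not parallel. We take each $S$ to be a finite-area hyperbolic surface truncated along horocycles, and the gluing maps to be affine.

We need the classical computation of Fuchsian Euler numbers (see [Go]). Identify $\partial\mathbb H^2$ with $\mathbb R/\mathbb Z$.

**(E)** A Fuchsian group uniformizing a closed surface does not lift to $\widetilde{\mathrm{PSL}}_2\mathbb R$. If it uniformizes the interior of a compact oriented surface $\Sigma$ with boundary, then for every lift the translation numbers of the oriented boundary elements sum to $\pm\chi(\Sigma)$.

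### 4.1. Coordinates adapted to a piece

Fix a piece $V$, a lift $\widetilde V$, its stabilizer $H$, and the fibre class $h\in H$. The lattice $\Gamma=H/\langle h\rangle$ acts on the Poincaré disc $B$.

The cover of $M$ corresponding to a JSJ torus is $T^2\times\mathbb R$ [Si; HRS]. So $\widetilde M/H$ is $V$ with open collars attached, and is a principal circle bundle over $B/\Gamma$. This gives an $\mathbb R$-action $x\mapsto x+s$ on $\widetilde M$ that commutes with $H$, satisfies $x+1=hx$, and has quotient $\pi:\widetilde M\to B$.

Choose a smooth connection on this bundle, the product connection in the graph case. Define charts
$$c_x:\widetilde M\to T_{\pi x}B\times\mathbb R.$$
The first coordinate of $c_x(y)$ is $\exp_{\pi x}^{-1}\pi y$. The second is the height of $y$ above the horizontal lift, starting at $x$, of the geodesic to $\pi y$. In these charts $h$ is the unit vertical translation.

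We also need a Lipschitz version $\varpi$ of $\pi$. Put $\varpi=\pi$ on $\widetilde V$. A component of $\widetilde M\setminus\widetilde V$, with boundary plane $F$, corresponds to a horoball $\{\operatorname{Im}>1\}$ in a half-plane model. On that component put
$$\varpi(y)=\inf_{y'\in F}\big(\operatorname{Re}\pi y'+Cd(y,y')\big)+i\big(1+d(y,F)\big).$$
The plane $F$ is undistorted [KL, Theorem 1.1]. So for large $C$ this defines an $H$-equivariant Lipschitz map $\varpi:\widetilde M\to B$.

Both $\pi$ and $\varpi$ are proper on $\widetilde M/\langle h\rangle$, and wherever they differ they take values in the same horoball. Hence the Euclidean distance $|\pi y-\varpi y|$ tends to $0$ as $y\to\infty$ modulo $h$.

### 4.2. An angle function

Let $L_x:\mathbb R\to\widetilde M$ be the proper path that equals the path of Lemma 2.2(2) on $[-1,1]$, and equals $h^n\alpha_x$ on $[n,n+1]$ for $n\ge1$ and $n\le-2$. It misses $r_x$. The conditions of Lemma 2.2 are open, so we may take both families of paths to be smooth.

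For $x$ in a compact set, the following hold uniformly in the chart $c_x$: $L_x(s)-(0,s)$ is bounded; $L_x'(s)$ is bounded; and $L_x$ stays a definite distance from $r_x$. The last statement follows from the openness of $\mathcal U$ and the periodicity of the two tails.

For $y\notin L_x$, the unit vector from $L_x(s)$ to $y$ traces a path in $S^2$ from the north pole to the south pole. Exactly one meridian closes it up to a curve bounding signed area $0$ modulo $4\pi$. Its longitude is a direction at $\pi x$, which points to some $\theta(x,y)\in\partial B$. This is Gauss's solid angle construction. The area integrand is $O(s^{-2})$ on the tails, so $\theta$ is well defined, continuous and $H$-equivariant.

When $y$ or $L_x$ moves at bounded speed, area is swept out at rate $O\big(\int|y-L_x(s)|^{-2}ds\big)$. This gives two estimates, uniform for $x$ in compact sets.

* **(A1)** In the chart $c_x$, the gradient of $\theta(x,\cdot)$ is bounded at any definite distance from $L_x$.
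* **(A2)** $|\theta(x,y)-\varpi y|\to0$ as $y\to\infty$ modulo $h$.

For (A2), move $L_x$ linearly to the vertical axis. The swept area is $O(1/d(\pi x,\pi y))$, and for the vertical axis the longitude points at $\pi y$.

Lift $(x,t)\mapsto\theta(x,\varphi_tx)$ to $\Theta:\widetilde M\times[0,\infty)\to\mathbb R$. There is a homomorphism $\tilde\rho:H\to\widetilde{\mathrm{PSL}}_2\mathbb R$, covering $H\to\Gamma$, with
$$\Theta(gx,t)=\tilde\rho(g)\Theta(x,t).$$
Let $\rho(g)$ be the translation number of $\tilde\rho(g)$, and put $k=\rho(h)$. On each subgroup $\langle g,h\rangle$, the function $\rho$ is an integer-valued homomorphism.

By Lemma 2.1, orbits tend to infinity modulo $h$. For fixed $T\ge0$, the function $s\mapsto\Theta(\varphi_sx,t-s)$ is continuous on $[0,T]$. By (A2) it is nearly constant modulo $\mathbb Z$ when $t$ is large. Thus
$$\Theta(x,t)-\Theta(\varphi_Tx,t-T)\longrightarrow0\qquad(t\to\infty).\tag{4.1}$$

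Let $\delta\in H$ be a commutator projecting to the boundary of a one-holed torus in $S$. Its image in $\Gamma$ is hyperbolic, with fixed points $\delta^\pm$, and $\rho(\delta)=\pm1$ by (E). Let $\xi(y)\in\mathbb R$ be the position of the projection of $\varpi y$ to the axis of $\delta$, oriented towards $\delta^+$.

**Lemma 4.2.** $\sup_x|\xi(\varphi_Tx)-\xi(x)|=o(T)$.

*Proof.* Suppose not, and let $A=\langle\delta,h\rangle$. Projection to the axis is strongly contracting far from the axis. So there are arbitrarily long orbit segments that spend a definite fraction of their integer times in a fixed compact subset of $\widetilde M/A$. A limit of their empirical measures is a nonzero finite $\varphi_1$-invariant measure. Let $\mu$ be an ergodic component.

Suppose the bounded function $\xi\circ\varphi_1-\xi$ has mean zero. By Atkinson's theorem [At], some orbit then returns infinitely often to a compact subset of $\widetilde M/A$ with $\xi$ bounded. These returns lie in a compact set modulo $h$, contradicting Lemma 2.1.

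So the mean is nonzero, and for almost every $x$ the path $\varpi(\varphi_tx)$ converges to an endpoint of the axis. By (A2), $\Theta(x,t)$ converges to a lift $\Theta_\infty(x)$ of that endpoint. The function $\Theta_\infty$ takes countably many values, is constant on orbits by (4.1), and satisfies
$$\Theta_\infty(ax)=\Theta_\infty(x)+\rho(a)\qquad(a\in A).$$
Choose a compact set $K\subset\widetilde M$ on which $\Theta_\infty$ is constant and whose image has positive measure. By Poincaré recurrence, some orbit starting in $K$ visits $AK$ at arbitrarily large times. It can visit $aK$ only if $\rho(a)=0$. But $\ker\rho|_A$ is infinite cyclic, so this contradicts Lemma 2.1. ∎

**Lemma 4.3.** *If $k\ne0$ and $K$ is compact, then for large $|n|$ no forward orbit runs from $K$ to $h^nK$.*

*Proof.* Choose a ball about the origin of $B$ outside which the error in (A2) is less than $1/10$ for $x\in K$. By Lemma 2.1, $\varpi(\varphi_tx)$ lies in this ball only during boundedly many intervals of bounded length. On each of them $\Theta(x,\cdot)$ changes by a bounded amount, by (A1). On each complementary interval it changes as $\arg\varpi(\varphi_tx)/2\pi$ does, up to a bounded error.

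The change of this argument in unit time tends to zero near $\partial B$, and the time spent in any ball is uniformly bounded. Therefore $\Theta(x,T)=o(T)$, uniformly for $x\in K$.

Now let $\varphi_Tx=h^nx'$ with $x,x'\in K$. The paths $\varpi(\varphi_{T+t}x)$ and $\varpi(\varphi_tx')$ coincide. So the increments of $\Theta(x,T+\cdot)$ and $\Theta(x',\cdot)$ agree up to $O(1)$. By (4.1),
$$kn=\lim_{t\to\infty}\big(\Theta(x,T+t)-\Theta(x',t)\big)=\Theta(x,T)+O(1).$$
Since $T=O(|n|+1)$ by (1.1), $n$ is bounded. ∎

### 4.3. A degree

Call $(x,y)$ *clear* if $y+s\notin r_{x+s}$ for all $s$. This is an open condition. Given clear pairs $(x,y_0)$ and $(x,y_1)$, choose a continuous family of paths $\eta_s$ from $y_0+s$ to $y_1+s$ in $\widetilde M\setminus r_{x+s}$, with $\eta_{s+1}=h\eta_s$. These complements form a bundle over the circle with contractible fibres. So the family exists and is unique up to homotopy.

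The paths $\eta_s-s$ form a loop of paths with fixed endpoints, and so define a map $S^2\to\widetilde M\setminus\{x\}$. Let $\sigma(x;y_0,y_1)$ be its degree. It is additive under concatenation, locally constant, and $H$-invariant.

For $g\in H\setminus\{1\}$, every pair $(x,gx)$ is clear, because there is no closed orbit. Hence
$$\sigma(g):=\sigma(x;hx,gx)$$
is independent of $x$ and invariant under conjugation in $H$.

**Lemma 4.4.** *$\sigma$ is constant on $H\setminus\langle h\rangle$.*

*Proof.* Suppose $\sigma(g_1)\ne\sigma(g_2)$. After conjugating each $g_i$, we may assume that neither fixes $\delta^-$. Fix $x\in\widetilde V$ and a $\delta$-invariant path in $\widetilde V$ through $x$. Translate its portion from $x$ to $\delta^{-N}x$ by $g_1$ and by $g_2$, and join the results by a fixed path from $g_1x$ to $g_2x$. Since $g_i\delta^-\ne\delta^-$, the function $\xi$ is bounded below on the resulting path, independently of $N$.

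Applying $\delta^N$ gives a path in $\widetilde V$ from $\delta^Ng_1\delta^{-N}x$ to $\delta^Ng_2\delta^{-N}x$. It stays within $O(N)$ of $x$, and on it $\xi\ge cN-O(1)$ for some $c>0$. By conjugation invariance, $\sigma(x;hx,\cdot)$ takes different values at its ends. So $(x,y)$ is not clear for some $y$ on the path. That is, $y+s=\varphi_T(x+s)$ for some $s\in[0,1]$ and $T\ge 0$. By (1.1), $T=O(N)$, which contradicts Lemma 4.2. ∎

**Lemma 4.5.** *For large $N$, $k=\pm(\sigma(h^N)-\sigma(h^{-N}))$. If $\widetilde V'$ is an adjacent piece, with fibre class $h'$ and degree function $\sigma'$, then for large $N$*
$$\rho(h')=\pm\big(\sigma'(h^N)-\sigma'(h^{-N})\big).$$

*Proof.* For the first identity, let $b=h$ and $g_sy=y+s$. For the second, let $b=h'$ and take $x$ in the plane $F=\widetilde V\cap\widetilde V'$. The fibre action $+'$ of $V'$ acts on $F$ by translations. So on $F$ it agrees with a one-parameter group $g_s$ of isometries of $\widetilde M=B\times\mathbb R$, parabolic on $B$, with $g_1=b$. In both cases $g_s$ respects the charts $c_x$.

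The paths $g_s^{-1}L_{g_sx}$ form a loop of lines missing $x$. The associated angle is $g_s^{-1}\theta(g_sx,g_sx)$. Its winding number is $\rho(b)$, because the lifts of $g_s$ starting at the identity have fixed points in $\mathbb R$. By the definition of $\theta$ through area, this winding number is, up to sign, the degree with which the loop of lines surrounds $x$. For large $N$, the parts beyond $h^{\pm N}x$ are seen from $x$ in small polar caps, and can be discarded.

For $b=h$, what remains is the definition of $\sigma(x;h^{-N}x,h^Nx)$.

For $b=h'$, it differs from the definition of $\sigma'(x;h^{-N}x,h^Nx)$ by the loop of homeomorphisms $y\mapsto g_s^{-1}(y+'s)$. These fix $F$ pointwise. Close up all the paths by one path in $F\setminus\{x\}$. The degree is then the class of a torus in $H_2\big(S^1\times(\widetilde M\setminus\{x\})\big)=\mathbb Z$, and the loop of homeomorphisms acts trivially on this group. ∎

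*Proof of Theorem 4.1.* Suppose $k\ne0$. Fix $g\in H\setminus\langle h\rangle$ and a path $\eta$ from $x$ to $gx$. By Lemma 4.3, for large $|n|$ the pair $(x,y)$ is clear for every $y\in h^n\eta$. So $\sigma(h^n)=\sigma(h^ng)$. Lemmas 4.4 and 4.5 now give $k=0$. Thus $k=0$ in every case, and $\tilde\rho$ is a lift of $\Gamma$.

If $S$ is closed, this contradicts (E). Otherwise, consider any boundary torus of $V$. The elements $h^{\pm N}$ are not powers of the adjacent fibre $h'$. Lemma 4.4 for the adjacent piece and Lemma 4.5 give $\rho(h')=0$. Since $h$ and $h'$ generate a finite-index subgroup of the torus group, $\rho$ vanishes on that group. So every boundary translation number is zero, which contradicts (E) because $\chi(S)\neq0$. ∎

## 5. Sol manifolds

**Theorem 5.1.** *A quasigeodesic flow on a torus bundle with Anosov monodromy has a closed orbit.*

Assume there is none. After passing to a finite cover, $\widetilde M=\mathbb R^3$ with metric $e^{-2z}dX^2+e^{2z}dY^2+dz^2$. The group $G$ is generated by a lattice $A$ of horizontal translations and by
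$$\tau(X,Y,z)=(\lambda X,\lambda^{-1}Y,z+\log\lambda),\qquad\lambda>1.$$
A *level* is a plane $z\in(\log\lambda)\mathbb Z$. Any level can be moved to $z=0$ by a power of $\tau$. The constants $c,C>0$ depend only on the flow, unless a subscript indicates otherwise. We freely use time reversal and the symmetry $(X,Y,z)\mapsto(Y,X,-z)$.

In unit time, starting at height $z$, the coordinates $X,Y,z$ change by at most $Ce^z,Ce^{-z},C$ respectively. Two points with $|z|\le H$ and horizontal Euclidean distance $E$ satisfy
$$d\le C\big(1+H+\log(1+E)\big).\tag{5.1}$$
Together with (1.1), these estimates give:

* **(S1)** An orbit segment of duration $T\ge C$ has height range at least $cT$.
* **(S2)** There are $C_0$ and $\Lambda\ge2$ with the following property for large $S$. If an orbit $\gamma$ has height $0$ at time $0$, then $\gamma[-S,S]$ lies in the box $\{|z|\le C_0S,\ E\le e^{C_0S}\}$ about $\gamma(0)$. For $|t|\ge\Lambda S$, the point $\gamma(t)$ lies outside the larger box $\{|z|\le2C_0S,\ E\le e^{2C_0S}\}$.

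### 5.1. There are no isolated zigzags

**Lemma 5.2.** *Put $K=20\Lambda^3$. For each $\varepsilon>0$ and all large $T$, no orbit crosses a height interval of length $\varepsilon T$ three times during $[-T,0]$ and avoids its interior during $[0,KT]$. The same holds with time reversed.*

*Proof.* Take counterexamples $\gamma=(X,Y,z)$ with $T\to\infty$. Asymptotic notation refers to this sequence, and we pass to subsequences freely. Put $I=[-KT,KT]$.

**Step 1: choice of a level.** There is a level in the middle third of the height interval which, once moved to $z=0$, satisfies:

* **(G1)** $\int_Ie^{-|z|}dt=O(1)$.
* **(G2)** For each $R$ there is $L$ such that, for large $T$, if $t\in I$ and $|z(t)|\le R$, then $z$ takes both signs on $[t-L,t+L]$.

Indeed, there are at least $c\varepsilon T$ candidate levels, and their integrals in (G1) sum to $O(T)$. So (G1) holds, with a common bound, for at least half of them. For (G2), cover $I$ by intervals of length $L$. A level that fails for $(R,L)$ is within $R$ of the maximum or minimum of $z$ on one of them. So $O(RT/L)$ levels fail when $L\le T$. Take $L=C_\varepsilon R^3$, and sum over the integers $R\ge1$ with $L\le T$. For large $C_\varepsilon$, fewer than a quarter of the candidates are lost.

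By (G1), the zeros of $z$ in $I$ fall into a fixed number of clusters of bounded duration, separated by gaps tending to infinity. Choose a zero $t_k$ in each cluster, in increasing order. Put $v_k=\gamma(t_k)$ and $s_k=|v_k-v_{k-1}|$, in Euclidean distance. Distances between distinct $v_k$ tend to infinity, and we may assume their directions converge.

By (G2), the sign of $z$ changes across each cluster, and every time with $z=O(1)$ is within $O(1)$ of a cluster. (We use this only far from the ends of $I$.) By (G1), $Y$ varies by $O(1)$ on any interval in $I$ where $z\ge0$, and $X$ varies by $O(1)$ on any interval where $z\le0$. So the steps $v_k-v_{k-1}$ are alternately parallel to the two axes, up to $O(1)$.

**Step 2: steps increase before a long gap.** *Suppose $S\ge T$, $t_n-t_m\le S$, and $(t_n,t_n+2\Lambda S]\subset I$ contains no later cluster. Then $s_k/s_{k+1}\to0$ for $m<k<n$.*

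We use downward induction on $k$. By symmetry, assume $z>0$ on the interval $(u_0,u_1)$ between clusters $k-1$ and $k$. Put $\Delta=Y(v_{k+1})-Y(v_k)$, so that $|\Delta|=s_{k+1}+O(1)$.

Fix $a=(a_1,a_2)\in A$, with $a_2\ne0$, that is not parallel to any limit direction of the vectors $v_i-v_j$. Put $w=X-(a_1/a_2)Y$. Say that a point is *between* if its $w$-coordinate lies between those of $v_{k-1}$ and $v_k$. We claim:
$$v_{k+1}\text{ is between}\iff k+1<n\text{ and }v_{k+2}\text{ is between}.\tag{5.2}$$

Choose integers $j_1<j_2$, with $j_2-j_1=O(1)$, such that $[j_1,j_2]a_2$ contains $\Delta$ with a margin exceeding all the bounded variations of $Y$ above. Then $|j_i|\to\infty$. For a very large $t_\infty$, depending on $T$, consider
$$\Psi(u,u',r)=\gamma(u')-\gamma(u)-ra$$
on the 3-cell $u_0\le u\le u_1$, $u\le u'\le t_\infty$, $j_1\le r\le j_2$. We compute its degree over $0$ in two ways.

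First apply Lemma 2.2 with $h=a$ and $H=A$. Put
$$p(x,r)=\alpha_x(r-j)-x+ja\qquad(r\in[j,j+1]).$$
This is never zero in our range of $r$. For $x$ at height $0$ we have $|p(x,r)-ra|\le R$, where $R$ depends only on $a$. Deform $ra$ linearly to $p((X(u),Y(u),0),r)$, and then raise the height of the first argument to $z(u)$. No zero occurs on the boundary of the cell during this homotopy:

* On $r=j_i$, there is none because there are no closed orbits.
* On $u'=u$, the deformed vector is nonzero.
* On $u'=t_\infty$, there is none because $t_\infty$ is large.
* On $u=u_0$ or $u_1$, a zero would put $\gamma(u')$ within $R$ of $\gamma(u)+ra$. By (S2) and (G2), $u'$ would be within $O(1)$ of a cluster. This contradicts the choice of the direction of $a$.

At the end of the homotopy there are no zeros at all, since $\alpha_{\gamma(u)}$ misses the orbit of $\gamma(u)-ja$. So the degree is $0$.

On the other hand, a zero of $\Psi$ has $z(u')=z(u)>0$ and $Y(u')-Y(u)=\Delta+O(1)$. By (S2), it also has $u'<t_n+\Lambda S$. By induction, $|Y(v_l)-Y(v_k)|/|\Delta|\to\infty$ for $k+3\le l\le n$. So $u'$ lies in the interval $J$ that starts at the beginning of cluster $k+1$ and ends at the end of cluster $k+2$, or at $t_n+\Lambda S$ if $k+1=n$.

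On $[u_0,u_1]\times J$, the $Y$-equation determines a unique $r\in(j_1,j_2)$. So the degree is, up to sign, the intersection number of the projections of $\gamma[u_0,u_1]$ and $\gamma(J)$ to the $(w,z)$-plane. Both lie in the upper half-plane, except for bounded pieces at the ends of $\gamma(J)$, which are far from the ends of the first arc. If $k+1=n$, then by (S2) the second arc ends above, or far to one side of, the first. The intersection number therefore vanishes exactly when (5.2) holds. This proves the claim.

Now suppose $s_k\ge c's_{k+1}$ for some $c'>0$. After reflecting and translating the coordinates, we have, up to $O(1)$,
$$v_{k-1}=(-s_k,0),\quad v_k=(0,0),\quad v_{k+1}=(0,\Delta),\qquad\Delta>0.$$
Apply (5.2) with $a_1/a_2=\mu$ and with $a_1/a_2=-\mu'$, where $0<\mu,\mu'<c'/2$. The point $v_{k+1}$ is between for the first choice and not for the second. Hence $k+1<n$. Writing $v_{k+2}=(x,\Delta)$, we get $x\le\mu\Delta+O(1)$ and $x\ge-\mu'\Delta-O(1)$. So $s_{k+2}=O(s_{k+1})$, contradicting the inductive hypothesis.

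**Step 3.** Let $t_n$ belong to the last cluster. There are at least three clusters in $[-2T,0]$. Apply Step 2 with $S=10\Lambda^2T$ to all the $t_k\ge t_n-S$. The corresponding points lie within $2s_n\le2e^{2C_0T}$ of $v_n$. By (S2), their times all lie in $[t_n-2\Lambda T,t_n]$. The first of them is therefore preceded by a gap of length at least $4\Lambda^2T$. Step 2, with time reversed and $S=2\Lambda T$, gives $s_n/s_{n-1}\to0$. But we have just shown that $s_{n-1}/s_n\to0$. ∎

### 5.2. Monotone segments

An orbit segment is *$D$-ascending* if $z(t')\ge z(t)-D$ whenever $t\le t'$ in it. Define *$D$-descending* similarly. Let $D$ be large. By (S1):

* **(S3)** A $D$-ascending segment of duration $\ell\ge CD$ gains height at least $c\ell$.

Summing geometric series, we see that on a $D$-ascending segment from height $z_0$ to height $z_1$,
$$X\text{ varies by at most }C_De^{z_1},\qquad Y\text{ varies by at most }C_De^{-z_0}.\tag{5.3}$$

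**Lemma 5.3.** *There is $\varepsilon_1>0$ such that, for any fixed $C_1$ and all large $D$:*

1. *A $C_1D$-ascending segment is $D$-ascending after deleting time $O(D)$ from each end.*
2. *Some entire orbit is $D$-ascending or $D$-descending.*
3. *Suppose an orbit is $D$-ascending on $[t_0,t']$, where $t'-t_0\ge CD$ and $t'$ is maximal. Let $t_1$ be a time of greatest height in this interval. Then $t'-t_1=O(D)$, and the orbit is $D$-descending on $[t_1,t_1+\varepsilon_1(t_1-t_0)]$.*

*Proof.* (1) Consider a drop of size $D$ far from the ends. By (S3), its height interval is crossed three times within time $O(D)$, and is then avoided until the end of the segment. This contradicts Lemma 5.2.

(2) A typical orbit of an ergodic measure satisfies $z(t)=bt+o(|t|)$, and $b\ne0$ by (S1). Say $b>0$. Then
$$H(t)=z(t)-\min_{t'\ge t}z(t')=o(|t|).$$
Suppose $H>D$ somewhere, and fix a large constant $C_2$. There is a time $t$ with $H(t)>D$ such that $H\le2H(t)$ within time $C_2H(t)$ of $t$. Otherwise repeated doubling would contradict $H(t)=o(|t|)$.

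The orbit is $2H(t)$-ascending on this window. By (S3), the drop of size $H(t)$ starting at $t$ is completed within time $CH(t)$. For large $C_2$ this contradicts (1), applied with $H(t)/2$ in place of $D$ and with $C_1=4$.

(3) By (S3), $t'-t_1=O(D)$. Let $t_2$ be a time of least height on the maximal $D$-descending segment starting at $t_1$, with $t_2=\infty$ if that segment is infinite. Continue alternately, and put $\ell_k=t_{k+1}-t_k$. For $k\ge1$, the height change on a finite interval $[t_k,t_{k+1}]$ is at least $D$ and is comparable to $\ell_k$.

Suppose $\ell_1<\varepsilon_1\ell_0$. The $\ell_k$ are bounded below, so some $k\ge1$ has $\ell_k<\varepsilon_1\ell_{k-1}$ and $\ell_{k+1}\ge\varepsilon_1\ell_k$. A height interval of length $c\varepsilon_1\ell_k$ adjacent to $z(t_{k+1})$ is then crossed three times within time $C\ell_k$. By (S3), it is avoided during the preceding time $(1/\varepsilon_1-C)\ell_k$. Choosing $\varepsilon_1$ small and then $D$ large contradicts Lemma 5.2. ∎

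**Lemma 5.4.** *Given $D$, there are $R$ and $N$ with the following property. Suppose a continuum in $\{z=0\}$ consists of points whose orbits are all $D$-ascending on $[-N,N]$, or all $D$-descending on $[-N,N]$. Then $X$ and $Y$ vary by less than $R$ on it.*

*Proof.* Take the ascending case. If the conclusion fails, some subcontinuum lies in a square of side $R/2$ and has $X$- or $Y$-range at least $R/4$. Suppose it is the $Y$-range. The other case uses backward time.

By (5.3), $Y(\varphi_Nx)$ is within $C_D$ of $Y(x)$. Choose $R$ large, independently of $N$. By connectedness, there are then a point $x$ of the subcontinuum and a lattice point $a\in A$ in the square with $Y(\varphi_Nx)=a_2$. For $0\le t\le N$, (5.3) gives
$$|Y(t)-a_2|\le C_De^{-z(t)},\qquad |X(t)-a_1|\le C_{D,R}\,e^{z(t)}.$$
So this segment, translated by $-a$, stays within a distance independent of $N$ of the $\tau$-invariant vertical axis. Lemma 2.1 now bounds $N$. ∎

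### 5.3. Proof of Theorem 5.1

Put $F(x)=z(\varphi_Wx)-z(\varphi_{-W}x)$, with $W=CD$. By (S3), $F>0$ at the middle of a $D$-ascending segment of duration $2W$, and $F<0$ at the middle of a $D$-descending one. Conversely, a segment on which $F>0$ is $C_1D$-ascending, with $C_1$ independent of $D$.

Fix $D$ as in Lemma 5.3, and $R,N$ as in Lemma 5.4. We then choose large constants $k_1,k_2,L,T$, in this order.

Reversing time if necessary, take $x_0$ at height $0$ on an entire $D$-ascending orbit. Put $x_s=x_0+(s,0,0)$. Let $(-\alpha(s),\beta(s))$ be the maximal interval about $0$ on which $F(\varphi_tx_s)>0$, with $\alpha=\beta=0$ if $F(x_s)\le0$. Both functions are lower semicontinuous, and both are infinite at $s=0$.

By Lemmas 5.3(1) and 5.4, there is a first $s_*>0$ at which $\min(\alpha,\beta)\le L$. For $0\le s\le s_*$ the orbit is $D$-ascending on $[-L/2,L/2]$, since this is a closed condition. Hence $\alpha,\beta\ge L/3$ there. By symmetry, assume $\beta(s_*)\le L$.

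Let $s\le s_*$ and $\beta(s)<\infty$. By Lemma 5.3(1) and (3), the orbit ascends to a peak at time $\beta(s)+O(D)$, and is then $D$-descending for time at least $\varepsilon_1L/4$. In particular $F<0$ at some time $\beta(s)+O(D)$. So $\min(\beta,T)$ has local oscillation $O(D)$. A partition of unity gives a continuous function $b$ on $[0,s_*]$ within $O(D)$ of $\min(\beta,T)$.

Put $m(s)=z(\varphi_{b(s)}x_s)$ and $m_*=m(s_*)\le CL$. We have $m(s)\ge cT$ whenever $\beta(s)\ge T$, and in particular at $s=0$. So there is an interval $[s_1,s_2]$ on which $m_*\le m\le m_*+k_1$, with $m(s_1)=m_*+k_1$ and $m(s_2)=m_*$. On this interval $\beta<T$, so the peak has height $m(s)+O(D)$.

Choose a level $\ell$ within $\log\lambda$ of $m_*-k_2$. Over $[s_1,s_2]$, consider the two strips
$$b(s)-\varepsilon_1L/8\le t\le b(s),\qquad b(s)\le t\le b(s)+\varepsilon_1L/8.$$
In each, $z(\varphi_tx_s)-\ell$ has opposite signs on the two bounding graphs. So each contains a continuum of zeros joining $s=s_1$ to $s=s_2$. For $k_2$ and $L$ large, the images of these continua satisfy the hypothesis of Lemma 5.4 at level $\ell$. Hence $X$ varies by at most $Re^\ell\le Re^{m_*}$ on each.

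Finally, consider one of these orbits, and a point at level $\ell$ on each side of its peak. Their $X$-coordinates satisfy
$$c_De^{m(s)}\le|X^+-X^-|\le C_De^{m(s)}.\tag{5.4}$$
The upper bound follows from (5.3). For the lower bound, take a level about $k_0$ below the peak, and move it to $z=0$. Points of the two sides at this level have $Y$-difference at most $C_D$. By (1.1) and (5.1), their Euclidean distance is at least $e^{ck_0}$. Below this level, $X$ changes by at most $C_D$ on each side. Taking $k_0=k_0(D)$ large, and $k_2$ much larger, proves (5.4).

Applying (5.4) at $s_1$ and $s_2$ gives $c_De^{k_1}\le C_D+2R$. This is false for large $k_1$. ∎

## 6. Conclusion

*Proof of Theorem A.* By Section 2 we may assume that $M$ is orientable and aspherical. By geometrization (see [AFW]), one of the following holds:

* $M$ has a hyperbolic piece;
* $M$ is Seifert with hyperbolic base, or is a non-geometric graph manifold;
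* $M$ is finitely covered by a torus bundle with Anosov monodromy;
* $M$ is finitely covered by a torus bundle with unipotent monodromy.

Theorems B, 4.1 and 5.1 cover the first three cases.

For irrational $\omega$, the torus map $(x,y)\mapsto(x+\omega,y+nx)$ has no periodic point. Its suspension is quasigeodesic, as every suspension is [Z]. As $n$ varies, these suspensions realize all unipotent torus bundles. ∎

*Proof of Proposition C.* Fenley [Fe] showed that some closed hyperbolic 3-manifolds carry Anosov flows $\psi$ whose lifted weak stable foliation has leaf space $\mathbb R$. Pass to a double cover, if necessary, to orient the strong stable foliation. Let $\Phi$ be the unit-speed flow along that foliation. Strong stable leaves are lines, so $\Phi$ has no closed orbit.

Let $Q$ be the space of strong stable leaves in $\widetilde M$. The flow $\psi$ acts on $Q$, and the quotient is the weak stable leaf space $\mathbb R$. The action is free: a strong leaf preserved by $\psi_t$, $t>0$, would contain a fixed point of this contraction, but Anosov flows on 3-manifolds have no null-homotopic closed orbits.

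By Novikov's theorem, a short strong unstable arc $I\subset\widetilde M$ meets each weak stable leaf at most once. So $\psi$ gives an open embedding $I\times\mathbb R\to Q$. Thus $Q\to\mathbb R$ is a principal $\mathbb R$-bundle, and $Q\cong\mathbb R^2$. The surfaces $\psi_{\mathbb R}(I)$ are local sections of $\widetilde M\to Q$. This map is therefore a trivial principal bundle for the lift of $\Phi$, so $\Phi$ is product-covered.

The action of $\pi_1M$ on $Q$ is cocompact because $M$ is compact, and free because $\Phi$ has no closed orbit. ∎
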